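# Weyl groups without sections and the cohomology of principal leaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed singular Riemannian foliation of a sphere, such as the orbit decomposition of a representation of a compact connected Lie group, has in general no section. We attach a finite Weyl group to it nevertheless. We prove that the rational cohomology ring of a principal leaf is the coinvariant algebra of this group tensored with an exterior algebra on odd generators, and that this ring determines the rational homotopy type of the leaf. The same holds on every simply connected rational homology sphere.

**Table of contents**

1. Introduction
2. Walls
3. Reflection groups and linear foliations
4. Proof of the main theorem
5. Orbits and singular leaves

## 1. Introduction

A representation of a compact connected Lie group is polar if some linear subspace, called a section, meets all orbits orthogonally. A finite reflection group $W$ then acts on the section. It determines the invariant functions (Palais and Terng [23]) and the basic differential forms (Michor [20], building on Solomon [25]). It also governs the topology of the orbits: if all multiplicities are even, the cohomology of a principal orbit is the coinvariant algebra of $W$. This goes back to Borel [2] and Bott and Samelson [3], and was extended to isoparametric submanifolds by Münzner [22] and by Hsiang, Palais and Terng [14].

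Most representations have no section, and many singular Riemannian foliations of spheres do not come from a group [8], [24]. For these, less is known about the leaves. Grove and Halperin [12] found their rational homotopy types in codimension one. Ghys [11] showed that the generic leaves of regular foliations of spheres are rational homology spheres. In general, Galaz-García and Radeschi [10] described the fundamental group of a principal leaf. Khalili Samani and Radeschi [16] proved that it is a nilpotent space, answering the first half of a question of Grove, Wilking and Yeager [13] about the topology of leaves.

In this paper we determine the form of the rational homotopy type of a principal leaf $L$, in every codimension and with neither a section nor a group. The boundary pieces of the leaf space of even multiplicity define a finite Weyl group $W$, and Theorem 2.5 says that
$$H^*(L;\mathbb Q)\cong S(E)/\big(S(E)^W_+\big)\otimes\Lambda(u_1,\dots,u_r),\qquad \deg u_k\ \text{odd}.$$
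So Borel's theorem on flag manifolds and Hopf's theorem on Lie groups account for all principal leaves in spheres. This appears to be new even for representations.

The proof starts from a classical remark. For a fibration of a sphere, the family of pointed fibers is trivial over any one fiber, so the fiber is an H-space. For a singular foliation the family jumps. We show that, once certain linking classes are killed, the jump along a stratum of codimension $c$ affects only homotopy groups of degree less than $c$. The pointed family then extends canonically to a fibration over the whole sphere. This is in the spirit of the truncations in Gajer's intersection homotopy theory [9]. We also use the operators of Demazure [5], ideals stable under them as in Kac and Peterson [15], and the theorem of Félix and Halperin [6] on Gottlieb groups.

All homology and cohomology groups have rational coefficients.

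## 2. Walls

**2.1. Foliations and slices.** A singular Riemannian foliation is a partition into connected submanifolds, the leaves, with two properties. The tangent spaces of the leaves are spanned by smooth vector fields tangent to all leaves, and a geodesic normal to one leaf is normal to all leaves it meets. The foliation is *closed* if its leaves are closed.

Let $M$ be compact and simply connected, with such a foliation. We write $L_p$ for the leaf through $p$, and $L$ for a principal leaf, that is, one of maximal dimension and trivial holonomy. A tilde denotes the universal cover. We use the following facts.

1. ([21], [18, §2]) The components of the sets where $\dim L_p$ is constant are submanifolds, the *strata*. Let $N_p$ be the normal space at $p$ to its stratum, and $c(p)=\dim N_p$. The *slice* $N_p$ is foliated by the cone over a closed singular Riemannian foliation of its unit sphere, without point leaves. Near $p$, the foliation of $M$ is diffeomorphic to the product of $N_p$ with a foliation of some $\mathbb R^a$ by parallel affine subspaces. The regular set $M_{\rm reg}$ is given by $c=0$, and $c\ge2$ elsewhere. We write $F_p$ for a principal leaf of $N_p$.
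2. ([19, Theorem A]) A tube around $L_p$ is a disc bundle whose structure group consists of foliated linear isometries. So for $q$ near $p$ the projection $L_q\to L_p$ is a fiber bundle. It is a finite covering if $q$ lies in the stratum of $p$. If $q$ is regular, each component of its fiber is finitely covered by $F_p$.
3. ([18, Proposition 4.3]) If $v,w$ are normal to a leaf, and $\exp tv$ and $\exp tw$ lie in a common leaf for all small $t>0$, then they do so for all $t$.
4. ([16, Theorem A]) $L$ is a nilpotent space. Hence $H:=H^*(\tilde L)$ is finite dimensional.

**2.2. Walls.** A stratum is a *wall of multiplicity $m\geq1$* if its slices are $\mathbb R^{m+1}$, foliated by concentric spheres. Walls lie over the boundary of the leaf space. The frontier of a wall has codimension at least two in its closure, because the origin is the only point leaf of a slice.

Let $\Sigma_i$, $i\in\mathcal J$, be the walls whose multiplicity $m_i$ is even, and let $Q_i$ be their closures. If $x\in\Sigma_i$ and $q$ is a regular point near $x$, then $\tilde L_q\to\tilde L_x$ is the sphere bundle of the pulled back normal bundle of $\Sigma_i$.

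**2.3. Lemma.** *The local system $p\mapsto H^*(\tilde L_p)$ on $M_{\rm reg}$ is trivial, and each $\Sigma_i$ is orientable.*

*Proof.* The group $\pi_1(M_{\rm reg})$ is normally generated by small circles linking the walls of multiplicity one. Such a circle around $x$ lies in a leaf $L_q$ and acts on $\tilde L_q$ by a deck transformation. The normal circle bundle, pulled back to $\tilde L_x$, is principal, and its total space covers $L_q$. Lifting the circle action to $\tilde L_q$ joins the deck transformation to the identity. This proves the first claim.

An orientation of $N_x$, for $x\in\Sigma_i$, determines the Euler class of the vertical tangent bundle of $\tilde L_q\to\tilde L_x$. This class is nonzero and changes sign with the orientation. So the orientation system of $\Sigma_i$, pulled back to the normal sphere bundle, embeds in a trivial local system. ∎

**2.4. The Weyl group.** Orient the $\Sigma_i$. By 2.3, each of them defines the following objects on $\tilde L$:

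- the spherical class $a_i\in H_{m_i}(\tilde L)$ of the fiber;
- the Euler class $e_i\in H^{m_i}(\tilde L)$;
- the involution $\sigma_i$ of $H$ induced by the fiberwise antipodal map.

The invariants $H^{\sigma_i}$ are the cohomology of the base, and $H$ is free over them with basis $1,e_i$. So there is a unique operator $\partial_i:H\to H^{\sigma_i}$ with $h-\sigma_ih=e_i\,\partial_ih$. It satisfies
$$\partial_i(hh')=\partial_i(h)\,h'+\sigma_i(h)\,\partial_ih'.$$
Put $A_{ij}=\langle e_i,a_j\rangle$. These are integers with $A_{ii}=2$, and $A_{ij}=0$ if $m_i\ne m_j$.

Suppose now that $M$ is a rational homology sphere and that no $Q_i$ is a point. Let $\omega_i\in H^{m_i}(M\setminus Q_i)$ be the *linking class*, Alexander dual to the fundamental class of $Q_i$. We use the same letter for its restrictions. Then $\langle\omega_i,a_j\rangle=\delta_{ij}$, and in $H$ we have $\sigma_i\omega_j=\omega_j-\delta_{ij}e_i$.

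Let $E$ be the graded vector space with basis $(\omega_i)_{i\in\mathcal J}$. Define reflections of $E$ by
$$s_i\omega_j=\omega_j-\delta_{ij}\sum_kA_{ik}\omega_k .$$
The *Weyl group* $W$ of the foliation is the group they generate. We put $C(W)=S(E)/(S(E)^W_+)$.

**2.5. Main Theorem.** *Let $M$ be a compact simply connected Riemannian manifold with the rational homology of a sphere. Consider a closed singular Riemannian foliation of $M$ with more than one leaf, such that no wall of even multiplicity is a point. Then:*

1. *$W$ is finite, and $e_i=\sum_jA_{ij}\omega_j$ in $H$.*
2. *The linking classes generate a copy of $C(W)$ in $H^*(L)$, and there are classes $u_1,\dots,u_r$ of odd degrees $k_1,\dots,k_r$ with*
$$H^*(L)= C(W)\otimes\Lambda(u_1,\dots,u_r).$$
*The algebra $H^*(\tilde L)$ is obtained by omitting the $u_k$ of degree one.*
3. *$L$ is formal. It has the rational homotopy type of $\Phi\times S^{k_1}\times\dots\times S^{k_r}$, where $\Phi$ is the simply connected formal space with cohomology $C(W)$.*

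In the two excluded cases $L$ is itself a rational homology sphere. For $\mathbb R^{m+1}$ foliated by concentric spheres we regard the origin as the only wall. Then $W=\mathbb Z/2$ if $m$ is even, $W$ is trivial if $m$ is odd, and (1)–(3) hold for $L=S^m$. With this convention the theorem applies to every slice.

## 3. Reflection groups and linear foliations

**3.1. Invariants.** For a reflection $s$ of a vector space $E$ with root $\alpha$, the Demazure operator on $S(E)$ is $\partial_sf=(f-sf)/\alpha$.

Let $W$ be a finite group generated by reflections. By Chevalley [4], $S(E)^W$ is a polynomial algebra over which $S(E)$ is free. The algebra $C(W)$ has dimension $|W|$, and its only invariants are the constants. If the basic invariants have polynomial degrees $d_1,\dots,d_l$, then the top polynomial degree of $C(W)$ is $\sum(d_k-1)$.

**3.2. Lemma.** *Let $W$ be finite and generated by reflections $s_i$. Let $H$ be a finite dimensional graded $C(W)$-module, with operators $\partial_i$ of negative degree such that $\partial_i(ch)=\partial_{s_i}(c)h+s_i(c)\partial_ih$. Then $H$ is free.*

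*Proof.* The submodule $H_d$ generated by the elements of degree at most $d$ is stable under all $\partial_i$. Let $(h_k)$ be a basis of the degree $d$ part of $H_d/H_{d-1}$. It generates this quotient, in which
$$\partial_i\sum c_kh_k=\sum(\partial_{s_i}c_k)h_k.$$
In a nontrivial homogeneous relation $\sum c_kh_k=0$ of least degree, all $\partial_{s_i}c_k$ therefore vanish. So the $c_k$ are invariant, hence constant, which is absurd. Thus each $H_d/H_{d-1}$ is free. ∎

**3.3. Lemma.** *Let $s_1,\dots,s_l$ be reflections of a finite dimensional rational vector space $E$, without a common nonzero fixed vector. Suppose that a proper graded ideal $\mathfrak a\subset S(E)$ of finite codimension is stable under all $\partial_{s_i}$. Then the group $W$ generated by the $s_i$ is finite.*

*Proof.* Extend scalars to $\mathbb R$. Let $\mathcal T$ be the set of conjugates of the $s_i$. The ideal $\mathfrak a$ is stable under $W$, hence under $\partial_t$ for all $t\in\mathcal T$.

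First, two elements $s,t\in\mathcal T$ with the same root $\alpha$ are equal. Otherwise $st(v)=v+\lambda(v)\alpha$ for a linear form $\lambda\neq0$ with $\lambda(\alpha)=0$. Then $st=\exp(\alpha D)$ on $S(E)$, where $D$ is the derivation extending $\lambda$. The operator
$$\Delta=(st-1)/\alpha=-\partial_s\circ t-\partial_t$$
preserves $\mathfrak a$, and so does the locally finite series $D=\Delta-\frac12\alpha\Delta^2+\cdots$. Choose $v$ with $\lambda(v)=1$. Some $v^k$ lies in $\mathfrak a$, and applying $D^k$ gives $1\in\mathfrak a$, a contradiction.

Next let $E_0\subset E$ be an irreducible submodule, and put $\mathfrak a_0=\mathfrak a\cap S(E_0)$. Each $t\in\mathcal T$ either fixes $E_0$ pointwise or has its root in $E_0$. So $W$ acts trivially on $\mathfrak a_0/E_0\mathfrak a_0$. Since $S(E_0)$ is a semisimple $W$-module, $\mathfrak a_0$ is generated by invariants. It has finite codimension, so $S(E_0)$ is integral over $S(E_0)^W$. Hence all orbits in $E_0$ are finite, and $W$ acts on $E_0$ through a finite group.

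By the first step, only finitely many elements of $\mathcal T$ have their root in $E_0$. There is at least one, because $E^W=0$. Normalize these roots by an invariant inner product on $E_0$, and let $\alpha^\vee\in E^*$ be the coroots. The quadratic form $\sum(\alpha^\vee)^2$ on $E$ is $W$-invariant and definite on $E_0$. So $E_0$ has an invariant complement.

It follows that $E$ is a direct sum of irreducible submodules, and $W$ acts on each through a finite group. ∎

**3.4. Lemma.** *Let $N$ be a slice with $\dim N\le 2m+1$ which has a wall of multiplicity $m$. Then it has only one such wall, and the closure of this wall is a linear subspace.*

*Proof.* For a point $x$ of such a wall, let $P_x$ be the normal space to the wall and $S_x$ its unit sphere. By 2.1(3), each set $x+tS_x$ lies in one leaf. Rescaling and letting $t\to\infty$, we see that $S_x$ lies in one leaf.

Let $y$ be any point of a wall of multiplicity $m$. Since $2(m+1)>\dim N$, there is a unit vector $v\in P_x\cap P_y$. As $S_x\subset L_v$, we have
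$$P_x\subset\mathbb Rv+T_vL_v.$$
Along the line $y+tv$, both $v$ and the position vector are normal to the leaves. Hence so is $y$. Rescaling and letting $t\to\infty$ gives $y\perp T_vL_v$, because this space is spanned by smooth vector fields tangent to the leaves. Also $y\perp v$, since walls are cones. So $y\perp P_x$.

Thus every wall of multiplicity $m$ is an open subset of $P_x^\perp$. Its frontier has codimension at least two, so it is dense in $P_x^\perp$. ∎

**3.5. Corollary.** *Let $m$ be even and $M^m=\{p\in M:c(p)\le2m+1\}$. The sets $Q_i\cap M^m$ with $m_i=m$ are disjoint orientable submanifolds, closed in the open set $M^m$. They have disjoint saturated tubular neighborhoods $\rho:T_i\to Q_i\cap M^m$ inside $M^m$, such that:*

1. *the fiberwise antipodal map $\sigma_i$ of $T_i$ preserves every leaf;*
2. *$T_i\cap Q_j=\rho^{-1}(Q_j)$ for all $j\ne i$.*

*Proof.* Apply 3.4 to the slices. This gives disjoint submanifolds, which are orientable by 2.2 and 2.3. Form the tubes with the normal exponential map and a small radius function that is constant on leaves.

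By 2.1(3), the normal sphere bundle of a given radius over a leaf in $\Sigma_i$ lies in one leaf. By continuity the same is true over every leaf in $Q_i\cap M^m$. It is the whole leaf, since leaves are equidistant. This gives (1). It also shows that the stratification of $T_i\setminus Q_i$ is pulled back by $\rho$, which gives (2). ∎

## 4. Proof of the main theorem

We work in the $\infty$-category of spaces, so diagrams commute up to coherent homotopy. A subscript $\mathbb Q$ denotes rationalization.

**4.1. Facts from rational homotopy theory** (see [7]). Let $G$ be a simply connected rational space with finite dimensional cohomology. The space $B\mathrm{Aut}_*(G)$ classifies fibrations with fiber $G$ and a section. Its universal cover is rational. Let $\gamma:G\to B\mathrm{Aut}_*(G)$ classify $G\times G\to G$ with the diagonal section.

1. The kernel of $\gamma_*$ on $\pi_k(G)$ is the Gottlieb group. It contains the image of the connecting homomorphism of every fibration with fiber $G$. It vanishes for even $k$ [6].
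2. If $\gamma$ is null homotopic, then $G$ is an H-space. By Hopf's theorem it is then a finite product of spaces $K(\mathbb Q,k)$ with $k$ odd.

We also need the following.

3. Let $X$ be a closed connected oriented manifold of dimension $m\ge2$, and $Y$ a simply connected rational space. If $g:S^m\to Y$ becomes null homotopic after composition with the collapse $X\to S^m$, then $g$ is null homotopic.

To see this, let $X'$ be the complement of an open disc in $X$. By the Puppe sequence, $g$ factors through the suspension of the attaching map $S^{m-1}\to X'$. The attaching map is zero in reduced homology, and hence so is the adjoint $S^{m-1}\to\Omega\Sigma X'$ of its suspension. The rational homotopy of a connected loop space injects into its homology. So the suspension is rationally trivial.

**4.2. Systems.** A *chart* centered at $p$ is a small product neighborhood $O\cong\mathbb R^a\times N_p$ as in 2.1(1), (2). A *system* $Y$ on an open set $U\subset M$ is a functor from the poset of charts in $U$ to spaces, which sends inclusions of charts centered on the same stratum to equivalences. This is the same as a constructible cosheaf, or a functor on the category of entrance paths of $U$; see [17, A.6, A.9] and [1, §1.2].

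We write $Y_p$ for the value at a chart centered at $p$. So $Y$ is a fibration over each stratum, and there are maps $Y_q\to Y_p$ for $q$ near $p$. The homotopy limit $\Gamma(U,Y)$ is the space of *sections*. A section of a constant system is a map defined on $U$.

For a chart $O$ centered at $p$, the space $\{(x,y):x\in O,\ y\in L_x\}$ is homotopy equivalent to $L_p$. It contains the contractible diagonal, which serves as a base point. By 2.1(2), the universal covers of these spaces form a system $p\mapsto\tilde L_p$ of pointed spaces.

**Lemma.** *Let $Z\subset U$ be a relatively closed union of singular strata. Suppose that for all $p\in Z$ the space $Y_p$ is connected and $\pi_k(Y_p)=0$ for $k\ge c(p)-1$. Then the restriction $\Gamma(U,Y)\to\Gamma(U\setminus Z,Y)$ is an equivalence.*

*Proof.* Adding the strata in order of increasing codimension, we may assume that $Z$ is a single stratum, of codimension $c$. Let $S\to Z$ be its normal sphere bundle. A section over $U$ consists of:

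- a section over $U\setminus Z$;
- a section of the fibration $Y|_Z$;
- a homotopy between the two resulting sections of the pullback of $Y|_Z$ to $S$.

By hypothesis $Y_p\to\mathrm{Map}(S^{c-1},Y_p)$ is an equivalence. So pullback from $Z$ to $S$ is an equivalence on sections. Given the first datum, the other two therefore form a contractible space. ∎

**4.3. The induction.** We prove 2.5 by induction on $\dim M$. So we may assume that it holds for all slices.

Put $I(p)=\{i\in\mathcal J:p\in Q_i\}$. Each even wall of $N_p$ lies in some $\Sigma_i$ with $i\in I(p)$, and all these $i$ occur. Orient it like $\Sigma_i$. Then $\tilde F_p\to\tilde L$ sends its sphere class to $a_i$, and pulls $e_i$ back to its Euler class.

The Weyl group of the slice is finite and has no nonzero fixed vector, so its simple roots form a basis of its space $E$. By 2.5(1) for the slice, the Euler classes of its even walls are therefore linearly independent. In particular, no two of these walls lie in the same $\Sigma_i$. We conclude:

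> The even walls of $N_p$ correspond bijectively to $I(p)$, with the same numbers $A_{ij}$. On $\tilde F_p$, the class $\omega_i$ restricts to the linking class of the corresponding wall if $i\in I(p)$, and to zero otherwise.

**4.4. Characteristic maps.** Put $J_m=\{i:m_i=m\}$, and let $J$ be a union of some of the sets $J_m$. Let $E_J\subset E$ be spanned by the $\omega_j$, $j\in J$. For $I\subset J$, let $W_I$ be the group generated by the $s_i$, $i\in I$. Suppose that $W_J$ is finite.

For $I=I(p)\cap J$, the $W_I$-module $E_J$ is the sum of a trivial module and the corresponding module for the slice $N_p$. So by 4.3, $C(W_I)$ is a tensor factor of the coinvariant algebra of the slice. The two are equal if $I(p)\subset J$.

Let $B_I$ be the spatial realization of the algebra $S(E_J)^{W_I}$ with zero differential. It is a product of spaces $K(\mathbb Q,k)$ with $k$ even, and there are natural maps $B_I\to B_{I'}$ for $I\subset I'$. A section $b$ of the system $p\mapsto B_{I(p)\cap J}$ on $M$ gives compatible maps
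$$b_I:M_I\to B_I,\qquad M_I=M\setminus\bigcup_{j\in J\setminus I}Q_j .$$
We call $b$ a *characteristic map for $J$* if $b_\emptyset$ pulls each generator $\omega_j$ back to the linking class. A product of characteristic maps for the sets $J_m\subset J$ is one for $J$.

Suppose that $b$ is given, and put $U=M\setminus\bigcup_{i\notin J}Q_i$. This set is simply connected, since we removed a set of codimension at least three. The sets $M_I$ are saturated, so for $p\in U$ we can define
$$G_p=\text{the homotopy fiber of }(\tilde L_p)_{\mathbb Q}\to B_{I(p)}\text{ through the base point}.$$
This is a system of pointed spaces on $U$. They are simply connected, because the maps $\pi_2(\tilde L)\otimes\mathbb Q\to\pi_2(B_\emptyset)\to\pi_2(B_I)$ are onto.

Let $G$ be the value of the system at a point of $L$. It fibers over $\tilde L_{\mathbb Q}$ with fiber $\Omega B_\emptyset$, a product of rational odd spheres. So $H^*(G)$ is finite dimensional.

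**4.5. Lemma.** *There is a map $\kappa:U\to B\mathrm{Aut}_*(G)$ with the following properties.*

1. *It factors through $U_{\mathbb Q}$, and the composition $G\to\tilde L_{\mathbb Q}\to U_{\mathbb Q}\to B\mathrm{Aut}_*(G)$ is homotopic to $\gamma$.*
2. *Let $\sigma$ be a strata preserving diffeomorphism of an open set $U'\subset U$. If the pointed systems $(G_p)$ and $(G_{\sigma p})$ on $U'$ are equivalent, then $\kappa\circ\sigma\simeq\kappa$ on $U'$.*

*Proof.* Let $p\in U$ be singular, with $c=c(p)$ and $I=I(p)$, and let $q$ be a regular point near $p$. We first show that the homotopy fiber $\bar F$ of $G_q\to G_p$ satisfies
$$\pi_k(\bar F)=0\quad\text{for }k\ge c. \tag{$*$}$$

The homotopy fiber $\Phi_I$ of $B_\emptyset\to B_I$ is simply connected, and has cohomology $C(W_I)$ by 3.1. The homotopy fiber of $\tilde L_q\to\tilde L_p$ has universal cover $\tilde F_p$. So in degrees $k\ge2$, the space $\bar F$ has the same homotopy groups as the fiber of the induced map $(\tilde F_p)_{\mathbb Q}\to\Phi_I$.

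By 4.3 and the theorem for the slice, this map induces the inclusion
$$C(W_I)\to C(W_I)\otimes\Lambda=H^*(\tilde F_p),$$
where $\Lambda$ is an exterior algebra on odd generators. By the Eilenberg–Moore spectral sequence, its fiber has cohomology $\Lambda$. The fiber is simply connected, so its homotopy lies in the degrees of the generators of $\Lambda$. These are at most $\dim F_p\le c-1$, which proves $(*)$.

Now consider, for any $p\in U$, the $\infty$-groupoid of pointed spaces equipped with a pointed map to $G_p$. Let $Z_p$ be the component containing $G_q\to G_p$, for $q$ regular and near $p$. It does not depend on $q$, because the regular part of a chart is connected. Composition makes $p\mapsto Z_p$ a system. For regular $p$, the space $Z_p$ is contractible.

For singular $p$, the loop space $\Omega Z_p$ is the space of pointed self-equivalences of $G_q$ over $G_p$. This is a union of components of the space of pointed sections of a fibration over $G_q$ with fiber $\bar F$. As $G_q$ is simply connected, it is built from a point by attaching cells of dimension at least two. By $(*)$, the space of pointed sections therefore has trivial homotopy in all degrees $\ge c-2$. Hence $\pi_k(Z_p)=0$ for $k\ge c-1$.

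By Lemma 4.2, $\Gamma(U',Z)$ is contractible for every open $U'\subset U$. Forgetting the map to $G_p$ gives a morphism from $Z$ to the constant system $B\mathrm{Aut}_*(G)$. Let $\kappa$ be the image of a section of $Z$ over $U$. Then (2) follows from the contractibility of $\Gamma(U',Z)$.

Since $U$ is simply connected, $\kappa$ factors through $U_{\mathbb Q}$ by 4.1. On the regular set it classifies the pointed family $(G_p)$. Over $\tilde L$, this family assigns to a point the fiber of $\tilde L_{\mathbb Q}\to B_\emptyset$ through that point. It is thus pulled back from $\tilde L_{\mathbb Q}$, and over $G$ it is $G\times G$ with the diagonal section. This proves (1). ∎

**4.6. Lemma.** *Let $m$ be even and $J=\bigcup_{m'<m}J_{m'}$. Suppose that $W_J$ is finite and that $J$ has a characteristic map. Then for all $i\in J_m$,*
$$\sigma_i^*\omega_i=\omega_i-\sum_{j\in J_m}A_{ij}\,\omega_j\qquad\text{in }H^m(T_i\setminus Q_i).$$

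*Proof.* We use $U$, $G$ and $\kappa$ for this $J$. By Alexander duality, $U_{\mathbb Q}$ is $(m-1)$-connected, and the $\omega_j$ with $j\in J_m$ form a basis of $H^m(U)$. The spheres $a_j$ give the dual basis of $\pi_m(U_{\mathbb Q})$. They lift to $G$, since $\pi_m(B_\emptyset)=0$. So $\pi_m(G)\to\pi_m(U_{\mathbb Q})$ is onto.

As $m$ is even, $\gamma_*$ is injective on $\pi_m(G)$ by 4.1(1). By 4.5(1), $\kappa_*$ is then injective on $\pi_m(U_{\mathbb Q})$.

Let $X$ be a closed connected oriented $m$-manifold and $f:X\to U$ a map. As a map into $U_{\mathbb Q}$, it factors through the collapse $X\to S^m$. By 4.1(3) and the injectivity just shown,
$$\kappa\circ f\text{ is null homotopic}\iff f_*[X]=0\text{ in }H_m(U). \tag{$**$}$$

Put $U'=(T_i\setminus Q_i)\cap U$. This is a connected $\sigma_i$-invariant open set. It differs from $T_i\setminus Q_i$ by a set of codimension at least $m+3$, so the two have the same $H_m$.

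By 3.5(1), $\sigma_i$ acts on the system $(\tilde L_p)$ over $U'$. The linear homotopy from the identity to $\sigma_i$, along the fibers of $T_i$, preserves every set $M_I\cap T_i$ with $I\subset J$, by 3.5(2). So $b_I\circ\sigma_i\simeq b_I$, compatibly in $I$. Hence the pointed systems $(G_p)$ and $(G_{\sigma_ip})$ on $U'$ are equivalent, and $\kappa\circ\sigma_i\simeq\kappa$ on $U'$ by 4.5(2).

By Thom's theorem, a nonzero multiple of any $z\in H_m(U')$ has the form $f_*[X]$. If all $\omega_j$, $j\in J_m$, vanish on $z$, then by $(**)$ they also vanish on $\sigma_{i*}z$. So $\sigma_i^*\omega_i$ is a linear combination of the $\omega_j$. On a principal leaf in $T_i$ we have $\sigma_i\omega_i=\omega_i-e_i$, and evaluation on the $a_j$ gives the coefficients. ∎

**4.7. Lemma.** *Under the hypotheses of 4.6, the group $W_{J_m}$ is finite and $J_m$ has a characteristic map.*

*Proof.* Restricting 4.6 to a principal leaf gives $e_i=\sum_jA_{ij}\omega_j$ in $H$. So the homomorphism $S(E_{J_m})\to H$ intertwines $s_i$ with $\sigma_i$, and $\partial_{s_i}$ with $\partial_i$. Its kernel satisfies the hypotheses of 3.3. Hence $W_{J_m}$ is finite.

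We first construct the section over $M^m$. By 3.5, it must consist of a map to $B_\emptyset$ on the complement of the $Q_i$, $i\in J_m$, of maps $T_i\to B_{\{i\}}$, and of homotopies between them on the sets $T_i\setminus Q_i$. The first map is given by the linking classes.

The algebra $S(E_{J_m})^{s_i}$ is freely generated by the $\omega_j$ with $j\ne i$ and by $\omega_i\cdot s_i\omega_i$. By 4.6, the images of these generators in $H^*(T_i\setminus Q_i)$ are $\sigma_i$-invariant. Since $T_i\setminus Q_i$ is up to homotopy an oriented bundle of even dimensional spheres, they extend to $T_i$. As $B_{\{i\}}$ is a product of Eilenberg–MacLane spaces, this gives the required maps and homotopies.

It remains to extend the section over the points $p$ with $c=c(p)\ge2m+2$. Put $I=I(p)\cap J_m$. The homotopy of $B_I$ lies in the degrees $md$, where $d$ is the polynomial degree of a basic invariant of $W_I$.

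- If $d\le2$, then $md\le c-2$.
- If $d\ge3$, the invariant belongs to an irreducible factor of rank at least two. By 3.1, $md$ is then at most the top degree of $C(W_I)$, which is at most $\dim F_p$ by 4.4 and the theorem for the slice. The slice has at least two walls, so $F_p$ is not a whole sphere of $N_p$. Hence $md\le\dim F_p\le c-2$.

So Lemma 4.2 extends the section to $M$. ∎

**4.8. The universal cover.** By 4.6, 4.7 and induction on $m$, part (1) of the theorem holds, and $\mathcal J$ has a characteristic map $b$. From now on we take $J=\mathcal J$, so that $U=M$.

The map $L\to M_{\mathbb Q}$ is null homotopic, since $\dim L<\dim M$. This has two consequences.

First, $\gamma$ is null homotopic by 4.5(1). By 4.1(2), $G$ is a product of spaces $K(\mathbb Q,k)$ with $k$ odd.

Second, $b_{\mathcal J}:M\to B_{\mathcal J}$ is null homotopic on $L$. So $S(E)^W_+$ maps to zero in $H^*(L)$, and $\tilde L_{\mathbb Q}\to B_\emptyset$ lifts to the homotopy fiber $\Phi$ of $B_\emptyset\to B_{\mathcal J}$. We have $H^*(\Phi)=C(W)$, and $H$ is free over $C(W)$ by 3.2.

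Let $\bar L$ be the homotopy fiber of $\tilde L_{\mathbb Q}\to\Phi$. It is simply connected, and by Eilenberg–Moore its cohomology is $H\otimes_{C(W)}\mathbb Q$, which is finite dimensional. There is a fiber sequence
$$\bar L\to G\to\Omega B_{\mathcal J}.$$
The connecting homomorphism into $\pi_k(\bar L)$ vanishes for odd $k$, because $\Omega B_{\mathcal J}$ has only odd homotopy. It vanishes for even $k$ by 4.1(1). So $\pi_*(\bar L)\to\pi_*(G)$ is injective.

Composing with a suitable projection of $G$, we see that $\bar L$ is also a product of spaces $K(\mathbb Q,k)$ with $k$ odd. Hence $H\otimes_{C(W)}\mathbb Q$ is an exterior algebra $\Lambda$ on odd generators. Lifting these generators to $H$ gives an algebra homomorphism $C(W)\otimes\Lambda\to H$. It is onto, and by freeness it is an isomorphism.

**4.9. End of the proof.** We claim that $H_1(L)$ is spanned by orbits of loops of diffeomorphisms of $L$. This is close to the analysis of $\pi_1(L)$ in [10].

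Over $M_{\rm reg}$, the holonomy coverings of the leaves form a bundle with fiber $L$ and a section. Over a principal leaf it is $L\times L$ with the diagonal. A loop $\lambda$ in $L$ bounds a disc in $M$ which meets the singular strata only in finitely many points of walls of multiplicity one. Remove small discs around these points. We may arrange that their boundaries are normal circles lying in principal leaves.

Over these circles the bundle is a product. So it extends over the whole disc, where it is trivial. In a trivialization, the section is a map from the punctured disc to $L$. It shows that $\lambda$ is homologous to the orbit of a loop of diffeomorphisms plus a sum of fibers of circle bundles with total space $L$. Such a fiber is an orbit of a circle action if the bundle is orientable. Otherwise it is homologous to its negative. This proves the claim.

Choose $n$ loops of diffeomorphisms whose orbits form a basis of $H_1(L)$, and compose them. We get a map $(S^1)^n\times\tilde L\to L$, which is an isomorphism on higher homotopy groups. It embeds $\mathbb Z^n$ in $\pi_1(L)$ with finite index, because $\pi_1(L)$ is finitely generated and nilpotent. As $L$ is a nilpotent space, this map is a rational equivalence.

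So $H^*(L)\cong H^*((S^1)^n)\otimes H$. By 4.8 the linking classes define a homomorphism $C(W)\to H^*(L)$, and lifting odd generators as before proves (2).

Finally, let $f_1,\dots,f_l$ be basic invariants of $W$. Choose cocycles on $L$ representing the $\omega_i$ and the $u_k$, and choose primitives of the $f_k(\omega)$. They define a morphism from the Sullivan algebra
$$S(E)\otimes\Lambda(\eta_1,\dots,\eta_l)\otimes\Lambda(u_1,\dots,u_r),\qquad d\eta_k=f_k,$$
to the polynomial forms on $L$. Since the $f_k$ form a regular sequence, (2) shows that it is a quasi-isomorphism. This algebra is formal, and it is a model of $\Phi\times S^{k_1}\times\dots\times S^{k_r}$. This proves (3). ∎

## 5. Orbits and singular leaves

**5.1. Corollary.** *In the situation of 2.5, the Betti numbers of $L$ add up to $2^r|W|$, and the Euler characteristic of $L$ is $0$ or $|W|$. If there is no wall of even multiplicity, for instance if the leaf space has no boundary, then $L$ is rationally a product of odd dimensional spheres.*

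This is immediate from 2.5 and 3.1. The theorem also shows that no nonformal homogeneous space, and no $\mathbb CP^k$ with $k\ge2$, is a principal leaf in a sphere. Every compact homogeneous space is an orbit of some representation, so the theorem does not extend to all leaves.

**5.2. Equivariant cohomology.** For group actions, $C(W)$ can be described by the evaluation map of the Cartan model considered in [20, 5.4].

**Corollary.** *Suppose that the foliation in 2.5 consists of the orbits of a compact connected Lie group $K$. Then the image of $H^*_K(L)\to H^*(L)$ is $C(W)$.*

*Proof.* The reduced cohomology of $M\setminus Q_i$ vanishes below degree $m_i$, and $H^{m_i+1}(BK)=0$. So $\omega_i$ extends to an equivariant class, and the image contains $C(W)$.

Conversely, let $K_0$ be the identity component of a principal isotropy group. The finite covering $K/K_0\to L$ is a rational equivalence, since $L$ is nilpotent. The Cartan algebra $H^*(BK_0)\otimes H^*(K)$ computes $H^*(K/K_0)$ and grades it by word length in the odd generators. The part of length zero is the image of $H^*(BK_0)$, and it contains the image of $H_K^*(L)$. It is also a quotient algebra of $H^*(L)$ in which all odd classes vanish. So its dimension is at most $\dim C(W)$. ∎

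For the adjoint representation of a semisimple group, $r=0$ and $W$ is the usual Weyl group, so we recover Borel's theorem.

For an example without a section, let $SO(n)$ act on $k$ copies of $\mathbb R^n$, with $2\le k<n$. There is one wall, formed by the $k$-tuples of rank $k-1$, and its multiplicity is $n-k$. The principal orbit is a Stiefel manifold. Rationally it has one even dimensional sphere factor if $n-k$ is even, and none otherwise, as the theorem predicts.

**5.3. Corollary.** *For a closed singular Riemannian foliation of any complete manifold, each component of the fiber of a projection $L\to L_p$ from a nearby principal leaf has the rational homotopy type described in 2.5(3). On a compact simply connected rational homology sphere, the universal cover of every leaf is rationally elliptic.*

*Proof.* Such a component is a principal leaf of the slice $N_p$, which gives the first statement. For the second, both $L$ and $F_p$ have finite dimensional total rational homotopy. By the exact homotopy sequence, so does $\tilde L_p$. Its cohomology is then of finite type, and it is bounded in degree because $\tilde L_p$ is a manifold. ∎

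Together with [16], this settles the question of Grove, Wilking and Yeager [13, Problem 4.8] when the ambient manifold is a rational homology sphere.
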